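\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\SL}{\mathrm{SL}(3,\mathbb C)}
\newcommand{\G}{\mathrm G_2}
\newcommand{\area}{\mathfrak a}

\title[Closed $\SL$-structures as boundaries and links]{Closed $\SL$-structures as boundaries and links of closed $\G$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two existence theorems for closed $\SL$-structures on arbitrary closed $6$-manifolds. First, such a structure bounds a compact manifold with a closed $\G$-structure if and only if an invariant of its periods, with values in $\Lambda^2_{\Q}\R$, vanishes. In particular, some invariant mean convex structures on nilmanifolds bound and others do not. Second, every closed spin $6$-manifold carries an exact $\SL$-structure tamed by one of its primitives. Equivalently, it is the link of a self-similar closed $\G$-structure. This is a $\G$ analogue of the existence theorem for contact structures.
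\end{abstract}

\maketitle

\section{Introduction}

A \emph{closed $\SL$-structure} on an oriented $6$-manifold $Y$ is a closed $3$-form $\rho$ which is \emph{definite}, i.e.\ pointwise equivalent to $\mathrm{Re}(dz_1\wedge dz_2\wedge dz_3)$. It induces an almost complex structure $J_\rho$. A \emph{closed $\G$-structure} on an oriented $7$-manifold is a closed positive $3$-form, and it restricts to a closed $\SL$-structure on every oriented hypersurface.

Donaldson \cite{D} asked when a closed $\SL$-structure on the boundary of a compact $7$-manifold extends to a closed $\G$-structure, and he singled out the class of mean convex boundary data. Fino and Salvatore \cite{FS} found the nilmanifolds which have invariant mean convex structures. They asked whether these structures extend over a manifold bounded by the nilmanifold.

Closed $\SL$-structures and coclosed $\G$-structures satisfy an $h$-principle \cite{CN,D,M}. The known proofs do not apply to closed $\G$-structures, because the normal component of a positive form along a hypersurface is confined to a convex cone. The existence problem for these structures is much less understood (see \cite{FF}).

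We shall say that $(Y,\rho)$ \emph{bounds} if $Y$ is the oriented boundary of a compact manifold with a closed $\G$-structure restricting to $\rho$. For $Y$ closed, write $[\rho]=\sum r_ia_i$, where $a_i\in H^3(Y;\Q)$ and the $r_i\in\R$ are linearly independent over $\Q$. Set
\[
\mathcal D(\rho)=\sum_{i<j}\langle a_i\cup a_j,[Y]\rangle\; r_i\wedge r_j\ \in\ \Lambda^2_{\Q}\R .
\]
This does not depend on the choices. It vanishes exactly when $[\rho]$ lies in a Lagrangian subspace of $H^3(Y;\R)$ defined over $\Q$.

\begin{theoremA}
A closed $\SL$-structure $\rho$ on a closed oriented $6$-manifold bounds if and only if $\mathcal D(\rho)=0$.
\end{theoremA}

No convexity assumption is needed. For nilmanifolds we deduce the following.

\begin{theoremB}
Each of the $28$ nilpotent Lie algebras with a mean convex closed $\SL$-structure has an associated nilmanifold on which some invariant mean convex structure bounds. On the other hand, the product of the $3$-dimensional Heisenberg manifold with $T^3$ has an invariant mean convex closed $\SL$-structure which does not bound.
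\end{theoremB}

Our second main result concerns the analogue of a contact form. We call a $2$-form $\omega$ on $Y$ a \emph{Liouville form} if $d\omega$ is definite and $\omega$ tames $J_{d\omega}$. This means that $d(e^\theta\omega)$ is a closed $\G$-structure on $\R_\theta\times Y$. Every closed $\G$-structure $\Phi$ on $\R\times Y$ with $\mathcal L_{\partial_\theta}\Phi=\Phi$ arises in this way, with $\omega=e^{-\theta}\iota_{\partial_\theta}\Phi$. We call such a $\Phi$ \emph{self-similar}, with \emph{link} $Y$.

The standard examples of Liouville forms come from coupled $\mathrm{SU}(3)$-structures, such as nearly K\"ahler structures and the invariant one on the Iwasawa manifold \cite{FFR,FS}. Invariant examples on nilmanifolds are rare \cite[Section 5]{FS}, and the torus has none. Without invariance, only the obvious obstruction remains.

\begin{theoremC}
A closed oriented $6$-manifold has a Liouville form if and only if it is spin. More precisely, every $\mathrm{SU}(3)$-structure is homotopic, through pairs formed by a taming $2$-form and a definite $3$-form, to a pair $(\omega,d\omega)$.
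\end{theoremC}

Theorems A and C together show that every closed spin $6$-manifold is the link at infinity of a complete manifold with a closed $\G$-structure (Corollary \ref{complete}).

We point out two limits of these results. In Theorem A the bounding manifold is not prescribed. So the theorem does not settle Donaldson's problem on a given manifold, nor whether $S^7$ has a closed $\G$-structure. In Theorem C the homothety $\partial_\theta$ need not be a gradient, so the structures obtained need not be coupled.

Both proofs begin with convex integration and holonomic approximation \cite{G,EM}. The strategy of reducing to a standard hole, and in Theorem C of joining all the holes to a model placed in advance, comes from the work of Borman, Eliashberg and Murphy on contact structures \cite{BEM}. Our local models are different, and we do not use their theorem. The model for Theorem A is assembled from pieces with the topology of the Bryant--Salamon manifolds \cite{BS}. It uses invariant forms on $S^2\times S^3$ like those in \cite{FH}.

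Section \ref{prelim} fixes notation and recalls the general tools. In Section \ref{reduction} we concentrate the failure of positivity in disjoint copies of a standard defect. We fill this defect in Section \ref{secA}, which proves Theorem A, and we treat nilmanifolds in Section \ref{secB}. Theorem C is proved in Section \ref{secC}, independently of Sections \ref{secA} and \ref{secB}.

\section{Preliminaries on definite forms}\label{prelim}

On $\R^6=\mathbb C^3$ we use coordinates $z_j=y_j+ix_j$, and on $\R^7$ we add a coordinate $x_0$. With $(i,j,k)$ running over the cyclic permutations of $(1,2,3)$, put
\begin{gather*}
e=dy_1\wedge dy_2\wedge dy_3,\quad \omega_0=\sum dy_i\wedge dx_i,\quad \varpi_i=dx_0\wedge dx_i+dx_j\wedge dx_k,\\
\rho_\lambda=\lambda e-\sum dy_i\wedge dx_j\wedge dx_k,\qquad
\varphi_\lambda=\rho_\lambda+dx_0\wedge\omega_0=\lambda e-\sum dy_i\wedge\varpi_i .
\end{gather*}
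Then $\rho_1$ and $\varphi_1$ are the standard definite and positive forms. We write $J_0$ for the standard complex structure, and $\area$ for the pull-back of the area form of the unit sphere by $y\mapsto y/|y|$.

We need the following facts from linear algebra; see \cite[Section 2.1]{D} for the first.
\begin{itemize}
\item[(L1)] A form $\rho+ds\wedge\beta$ on $\R\oplus\R^6$ is positive if and only if $\rho$ is definite and $\beta$ tames $J_\rho$. For definite $\rho$ and $v\ne0$, the kernel of $\iota_v\rho$ is the complex line through $v$.
\item[(L2)] The map $(x,y)\mapsto(c^{-1/2}x,cy)$ pulls $\varphi_\lambda$ back to $\varphi_{c^3\lambda}$. Hence $\varphi_\lambda$ is positive for all $\lambda>0$.
\item[(L3)] Suppose that $\varpi_1',\varpi_2',\varpi_3'\in\Lambda^2(\R^4)^*$ have definite Gram matrix for the wedge product. Then $\lambda e-\sum dy_i\wedge\varpi_i'$ is a $\G$-form for all $\lambda$ of one sign. Indeed, linear changes of $x$ and of $y$ reduce the triple to $(\varpi_i)$.
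\end{itemize}
We call $(\omega,\rho)$ a \emph{taming pair} if $\rho+d\theta\wedge\omega$ is positive. This condition is preserved by $\rho\mapsto\rho+a\wedge\omega$, for any $1$-form $a$. In particular, if $\omega$ is a Liouville form then so is $e^h\omega$, for every function $h$.

\begin{lemma}\label{pair}
Let $\sigma$ be a $2$-form of rank four on a $5$-dimensional space $V$, with kernel spanned by $X$, and let $\gamma\in\Lambda^3V^*$. Then $d\theta\wedge\sigma+\gamma$ is definite if and only if $\sigma$ and $\sigma'=\iota_X\gamma$ span a definite plane in $\Lambda^2(V/X)^*$. For fixed $\sigma$, the set of such $\sigma'$ is connected and its convex hull is $\Lambda^2(V/X)^*$.
\end{lemma}

\begin{proof}
Choose a covector $\xi$ with $\xi(X)=1$. We can write $\gamma=\xi\wedge\sigma'+b\wedge\sigma$ and absorb $b$ in $d\theta$. If $d\theta\wedge\sigma+\xi\wedge\sigma'$ is definite, then every non-trivial combination of $\sigma,\sigma'$ has rank four, so they span a definite plane. Conversely, an orthonormal basis of a definite plane consists of the real and imaginary parts of a complex volume form on $V/X$, and then the $3$-form is definite. Finally, the set in question is the product of $\R\sigma$ with the set of positive vectors in $\sigma^\perp\cong\R^{2,3}$.
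\end{proof}

Let $E\to M$ be a vector bundle. A \emph{principal subspace} of $J^1E$ is obtained from a $1$-jet by adding $\xi\otimes E$ to its derivative, for a fixed covector $\xi$. An open subset of $J^1E$ is \emph{ample} if every component of its intersection with a principal subspace has that subspace as its convex hull. We use two standard theorems in their relative forms.
\begin{itemize}
\item[(CI)] \emph{Convex integration} \cite{G}, \cite[Chapter 18]{EM}. Suppose that a section of an open ample subset of $J^1E$ is holonomic outside a compact set. Then the subset has a holonomic section which agrees with the given one outside any prescribed neighbourhood of that set.
\item[(HA)] \emph{Holonomic approximation} \cite[Chapter 3]{EM}. Let $\Sigma$ be the codimension-one skeleton of a triangulation of a compact manifold $M$, and let $F$ be a section of $J^1E$ which is holonomic near a subcomplex $A\supset\partial M$. After a small isotopy of the triangulation, fixed near $A$, there is a section of $E$ near $A\cup\Sigma$ whose $1$-jet equals $F$ near $A$ and is as close to $F$ as we wish.
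\end{itemize}

\section{Reduction to a standard defect}\label{reduction}

We treat two local problems together.
\begin{itemize}
\item[(I)] On $U=\R^7$ we have a closed $3$-form $\varphi$, and a positive form which equals $\varphi$ outside a compact set.
\item[(II)] On $U=\R^6$ we have a taming pair $(\omega,\rho)$ with $\rho=d\omega$ outside a compact set. We put $\varphi=d\omega+d\theta\wedge\omega$.
\end{itemize}
\emph{Adding} a $2$-form $\nu$ will mean replacing $\varphi$ by $\varphi+d\nu$ in case (I), and $\omega$ by $\omega+\nu$ in case (II).

\begin{proposition}\label{onedirection}
After adding a compactly supported $2$-form, $\varphi$ is positive outside a compact set $Z\subset U$, and near $Z$ there are a smooth coframe, written $(dx,dy)$, and a smooth function $\lambda$ with the following properties. We have $|\lambda|\le1$, $\lambda=1$ outside $Z$, and
\[
\text{\rm(I)}\quad\varphi=\varphi_\lambda,\qquad\qquad
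\text{\rm(II)}\quad\omega=K\omega_0,\quad d\omega=\rho_\lambda+a\wedge\omega,
\]
for some function $K>0$ and some $1$-form $a$.
\end{proposition}

\begin{proof}
Let $s$ be the last coordinate on $U$ and write $\varphi=\rho_s+ds\wedge\beta$. We first make $\rho_s$ definite.

In case (I) this is an open condition on the $1$-jet of the added form, and the given positive form provides a formal solution. The condition is ample (compare \cite{M}). Indeed, given a non-zero covector $\xi$ on a slice, a definite form can be written as $\xi'\wedge\sigma+\xi\wedge\sigma'$, with $\sigma,\sigma'$ forms on $\R^4$. By Lemma \ref{pair}, it remains definite after adding $\xi\wedge\beta'$ exactly when $\sigma$ and $\sigma'+\beta'|_{\R^4}$ span a definite plane. So (CI) applies.

In case (II) the restriction $\sigma$ of $\omega$ to the slices has rank four. Let the vector field $X$ span its kernel. We vary $\sigma$ among forms on the slices annihilated by $X$. Along the principal subspace of a covector $\xi$, the form $\iota_Xd\sigma$ is constant if $\xi(X)=0$, and arbitrary otherwise. By Lemma \ref{pair} the condition is again ample, so (CI) applies. The plane $\langle\partial_\theta,X\rangle$ is then a complex line for $J_{\rho_s}$. The form $\beta$ does not vanish on it, since $\omega(\partial_s,X)$ has not changed. By continuity $\beta$ is positive on this line.

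Choose a global frame $\vartheta_j$ for the $(1,0)$-forms of $J_{\rho_s}$ in case (I), and for those which annihilate $\langle\partial_\theta,X\rangle$ in case (II). Put $\kappa_j=i\vartheta_j\wedge\bar\vartheta_j$. There is a compactly supported function $k\ge0$ such that $\beta+k\sum\kappa_j$ tames $J_{\rho_s}$. Choose $1$-periodic functions $a_j\ge0$ of mean one with disjoint supports, and periodic primitives $A_j$ of $1-a_j$. For $N$ large, add the form $N^{-1}k\sum A_j(Ns)\kappa_j$. The result is
\[
\varphi=\rho_s+ds\wedge\Big(\beta+k\sum\big(1-a_j(Ns)\big)\kappa_j\Big)+O(1/N),
\]
with the error supported in $\operatorname{supp}k$. Define $\kappa_j'=\kappa_j+O(1/N)$ by using the $(1,0)$-part of $\vartheta_j$ for the new almost complex structure. In case (II) the line $\langle\partial_\theta,X\rangle$ is still complex, so $\iota_{\partial_\theta}\kappa_j'=0$. The form
\[
\psi=\varphi+k\sum a_j(Ns)\,ds\wedge\kappa_j'
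\]
is positive. The sets $Z_j=\operatorname{supp}\big(k\,a_j(Ns)\big)$ are disjoint; let $Z$ be their union.

We claim that, for each $j$, there is a coframe in which $\psi=\varphi_1$ and $ds\wedge\kappa_j'$ is a positive multiple of $e$. A shear $v\mapsto v+ds(v)v_0$ removes the $(2,0)+(0,2)$ part of the taming form and fixes $ds\wedge\kappa_j'$. A choice of unitary basis and a rescaling of $ds$ then give $\psi=\varphi_1$, with $ds\wedge\kappa_j'$ a positive multiple of $dx_0\wedge dy_1\wedge dx_1$. The claim follows because $\G$ is transitive on associative planes. The stabiliser $\mathrm{SO}(4)$ of $e$ is transitive on unit vectors in $x$-space, so in case (II) we may also require $\partial_\theta=K\partial_{x_0}$ with $K>0$. Since $U$ is contractible, these coframes can be chosen smoothly on $U$.

Near $Z_j$ we now have $\varphi=\varphi_{1-h}$, with $h\ge0$ supported in $Z_j$. By (L2) we can rescale the coframe so that $\varphi=\varphi_\lambda$ with $\lambda=(1-h)/(1+h)$. In case (II), the forms $dx_i$, $dy_i$ $(i\ge1)$ and $dx_0-K\,d\theta$ are forms on $U$, which gives the stated formulas.
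\end{proof}

Fix a smooth $f\colon[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac1{16}]$ and supported in $[0,\frac18)$. Let $L\ge R\ge1$ be parameters. In case (I) put $x'=x\in\R^4$. In case (II) put $t=x_1$ and $x'=(x_2,x_3)$. Set
\[
p=|x'|^2/R^2+|y|^2,\qquad E_c=\{p\le c\},\qquad f_R=f(|x'|/R).
\]
We also put $\hat x=x/R$ and $F=f_R$ in case (I), and $\hat x=(t/L,x'/R)$ and $F=f(|t|/L)f_R$ in case (II).

From now on, the constants implied by $O(\cdot)$ depend only on fixed cut-off functions, and on the implied constants in the hypotheses if there are any. They do not depend on $R$, on $L$ or on the manifold.

\begin{lemma}\label{boxes}
There is a radial function $g(y)\ge0$, supported in $\{|y|<\frac18\}$, with the following property. Let $R$, $L$ and the data of Proposition \ref{onedirection} be given. For small $\varepsilon$ there are finitely many affine charts, each given by $\varepsilon^{-1}$ times the coframe at its centre, a $2$-form $\nu$ supported near $Z$, and a function $\tilde\lambda$ near $Z$, such that:
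\begin{itemize}
\item[(i)] the boxes $\{|\hat x|\le5,\ |y|\le3\}$ of the charts are disjoint;
\item[(ii)] $1\le\tilde\lambda=O(1)$, and in each box $\partial_y\tilde\lambda=O(1)$ and $\partial_x\tilde\lambda=O(1/R)$;
\item[(iii)] in the coframe, $d\nu=(\tilde\lambda-\lambda-\sum_jF_jg_j)\,e+O(1/R)$, where $F_j,g_j$ denote $F,g$ in the $j$-th chart;
\item[(iv)] as $\varepsilon\to0$, both $\nu$ and the pull-back of $d\nu$ to the plane $y=0$ of each box tend to zero uniformly, when measured in the coframe.
\end{itemize}
\end{lemma}

\begin{proof}
Let $D$ be a constant, and use the metric for which $(d\hat x,dy/D)$ is orthonormal. Take a maximal $\frac{\varepsilon}{100}$-separated subset of $Z$. For small $\varepsilon$, each of its points has at most $n_0$ neighbours within distance $100\varepsilon$, where $n_0$ is an absolute constant. The coframes at neighbouring points differ by $o(1)$.

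Move the points one at a time in their $y$-directions, by at most $D/100$ in chart units. We require the $y$-coordinate of each point to differ by at least $7$ from those of the neighbours already moved. By comparing volumes, this is possible if $(D/100)^3>7^3n_0$, and we fix such a $D$. The moved points are the centres, and (i) holds for small $\varepsilon$. Every point of $Z$ has $|\hat x|<\frac1{16}$ and $|y|<D$ in some chart.

Choose a radial function $G\ge0$, supported in $\{|y|<2D\}$, with $G\ge2$ for $|y|\le D$. Choose $g$ with $\int g=\int G$. Then $(G-g)e=d\nu_1$ for a $2$-form $\nu_1$ on $\R^3$ supported in $\{|y|<2D\}$. Let $\nu$ be the sum over the charts of $\varepsilon^3F\nu_1$, and let $\tilde\lambda=\lambda+\sum F_jG_j$. At most $n_0+1$ terms are non-zero at any point. We have $d(F\nu_1)=F(G-g)e+dF\wedge\nu_1$ and $dF=O(1/R)$, and $F\nu_1$ pulls back to zero on every plane $y=\mathrm{const}$. This gives (ii)--(iv).
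\end{proof}

Let $\nu_0$ be the rotation-invariant $2$-form on $\R^3$ with $d\nu_0=-g\,e$. For $|y|\ge\frac18$ it equals $-m\,\area$, where $m>0$ is an absolute constant.

Next we bring each box to a standard form. Put $\delta=R^{-3}$ and $\mathcal T=\{|x'|\le3R,\ |y|\le3\}$, where in case (II) the variable $t$ ranges over an arbitrary interval. Write $\gamma_\lambda$ for $\varphi_\lambda$ in case (I), and for $\rho_\lambda$ in case (II). Let $s(t)>0$ satisfy $|(\log s)'|\le\delta$. We call a closed $3$-form $\gamma$ on $\mathcal T$ \emph{admissible with weight $s$} if
\begin{equation}\label{admissible}
\gamma/s=\gamma_{\tilde\lambda-cf_Rg}+O(1/R),\qquad \big|\,\gamma|_{y=0}\big|\le\delta s .
\end{equation}
Here $\gamma|_{y=0}$ is the pull-back, $1\le\tilde\lambda=O(1)$, $0\le c(t)\le1$, and the derivatives of $\tilde\lambda$ and $c$ in $t$ and $x'$ are $O(1/R)$. In case (I) we take $s=c=1$.

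\begin{lemma}\label{normalise}
Let $\gamma$ and $\Theta$ be admissible with weight $s$, and suppose that $\tilde\lambda=c=1$ for $\Theta$. There is a $2$-form $\nu=O(s)$, vanishing near $\{|x'|=3R\}\cup\{|y|=3\}$, such that $\gamma+d\nu=\Theta$ on $E_1$ and
\[
(\gamma+d\nu)/s=\gamma_{\lambda'}+O(1/R),\qquad 1\le\lambda'=O(1),
\]
outside $E_{1/32}$. The construction is local in $t$.
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed cut-off function of $(x'/R,y)$, equal to $1$ on $\mathcal T'=\{|x'|\le2R,\ |y|\le2\}$ and supported in $\{|x'|<3R,\ |y|<\frac52\}$. Let $b(y)\ge0$ have integral one and support in $\{2<|y|<\frac52\}$. Put
\[
\mu_0=\chi(\tilde\lambda-1)+(1-c)f_Rg,\qquad \mu=b\int\mu_0\,dy-\mu_0 .
\]
The function $\mu$ has integral zero in $y$. Apply a fixed linear operator solving the compactly supported Poincar\'e lemma on the $y$-ball, for instance Bogovskii's operator, which is bounded in the sup norm. It gives a form $\nu'=O(1)$, involving only the $dy_i\wedge dy_j$, with $d(s\nu')=s(\mu e+O(1/R))$. The function $\lambda'=\tilde\lambda-cf_Rg+\mu$ equals $1-f_Rg$ on $\mathcal T'$ and is at least $1$ elsewhere.

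On $\mathcal T'$ the closed form $\zeta=\gamma+d(s\nu')-\Theta$ is $O(s/R)$, and its pull-back to $y=0$ is $O(\delta s)$. Apply the homotopy formula, first contracting $y$ to $0$ and then $x'$ to $0$. This gives $\zeta=d\nu''$ with $\nu''=O(s/R+R\delta s)=O(s/R)$. Take $\nu=s\nu'-\chi'\nu''$, where the cut-off function $\chi'$ equals $1$ on $E_1$ and is supported inside $\mathcal T'$.
\end{proof}

\section{Proof of Theorem A}\label{secA}

In this section we are in case (I). The standard defect is the form
\[
\Theta=\varphi_1+d(f_R\nu_0)=\varphi_{1-f_Rg}+O(1/R)
\]
on the ellipsoid $E_1\subset\R^7$. For large $R$ it is positive outside $E_{1/32}$.

\begin{proposition}\label{filling}
For large $R$ there is a compact manifold $W$ with boundary $\partial E_1$, carrying a closed $\G$-structure which equals $\Theta$ near the boundary.
\end{proposition}

\begin{proof}
\emph{Step 1: invariant forms.} Let $T$ be the manifold of orthonormal pairs $(a,b)$ in $\R^4$. Complete $(a,b)$ locally to an oriented orthonormal frame $(a,b,c_1,c_2)$, and put
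\begin{gather*}
\alpha=\langle da,b\rangle,\qquad a_i=\langle da,c_i\rangle,\qquad b_i=\langle db,c_i\rangle,\\
A=a_1\wedge a_2,\qquad B=b_1\wedge b_2,\\
P=A+B,\qquad Q=\tfrac12(B-A),\qquad S=a_2\wedge b_1-a_1\wedge b_2 .
\end{gather*}
The structure equations give $d\alpha=-\sum a_i\wedge b_i$, $dP=0$ and $dQ=\alpha\wedge S$. The forms $P,Q,S,d\alpha$ are orthogonal for the wedge product. Their squares are $-1,\frac14,1,1$ times $-2A\wedge B$.

Given functions $u,q$ on the half-plane $\{(t,w):w>0\}$, consider the closed form
\begin{align*}
\varphi[u,q]&=d(uP+wQ-q\,dt\wedge\alpha)\\
&=q_w\,dt\wedge dw\wedge\alpha+dt\wedge(u_tP+q\,d\alpha)+dw\wedge(u_wP+Q)+w\,\alpha\wedge S .
\end{align*}
The flat form is of this kind. Put $x=\xi a$ and $y=rn$, where $\xi,r>0$ and $n_i=\varpi_i(a,b)$. Then
\begin{equation}\label{flatforms}
\area=P-d\alpha,\qquad \sum n_i\varpi_i=\xi\,d\xi\wedge\alpha+\xi^2A .
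\end{equation}
Since $\varphi_1=d(\frac13r^3\area-r\sum n_i\varpi_i)$, we get $\varphi_1=\varphi[u,q]$ with
\begin{equation}\label{flat}
t=(\xi^2-r^2)/R^2,\qquad w=r\xi^2,\qquad u=\tfrac13r^3-\tfrac12w,\qquad q=\tfrac12R^2r .
\end{equation}

Write $v=u+\frac12w$. We claim that $\varphi[u,q]$ is a $\G$-structure wherever
\begin{equation}\label{ineq}
q>0,\qquad q_w>0,\qquad 4q^2v_w(1-v_w)>v_t^2 .
\end{equation}
The last inequality says that $u_tP+q\,d\alpha$, $u_wP+Q$ and $S$ have definite Gram matrix. It holds for \eqref{flat}, since contractions of $\varphi_1$ have rank six, and so do the first two. The set of jets satisfying \eqref{ineq} is connected, so the sign required in (L3) is correct throughout this set. This proves the claim.

\emph{Step 2: singular orbits.} We describe two ways of extending $\varphi[u,q]$ over an interval of the line $w=0$. In each of them $u_1$ and $q_1$ are smooth.

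\emph{Type $1$:} $u=\mathrm{const}-\frac12w+w^3u_1(t,w^2)$ and $q=wq_1(t,w^2)$, with $u_1,q_1>0$. We collapse $T$ by $(a,b)\mapsto a$, and use $(a,wb)\in TS^3$ as a smooth coordinate. The forms $w\alpha$, $wA$ and $w^3B$ are smooth, so $\varphi[u,q]$ extends smoothly. At $w=0$ it equals
\[
u_1\,d(w^3B)-d(wA)+q_1\,dt\wedge d(w\alpha).
\]

\emph{Type $2$:} $u=u_0(t)+w^2u_1(t,w)$ and $q=-u_0'(t)+wq_1(t,w)$, with $u_0'<0$ and $q_1>0$. We collapse $T$ by $(a,b)\mapsto n$, and use $(x,n)=(\sqrt w\,a,n)\in\R^4\times S^2$ as a smooth coordinate. By \eqref{flatforms}, a primitive of $\varphi[u,q]$ is
\[
v\,\area-\sum n_i\varpi_i-(2u_1\,dw+w\,du_1+q_1\,dt)\wedge w\alpha .
\]
This is smooth, because $w\alpha=\sum n_i\varpi_i(x,\cdot)$. At $w=0$ its differential is
\[
u_0'\,dt\wedge\area-\sum dn_i\wedge\varpi_i+2q_1\,dt\wedge\sum n_i\varpi_i .
\]

The flat data \eqref{flat} have type $2$ for $t<0$ and type $1$ for $t>0$. Comparing with them and using (L3), we see that both extensions are $\G$-structures along $w=0$. Expanding in $w$ shows that \eqref{ineq} holds for small $w>0$.

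We say that $(u,q)$ has type $\bar1$ or $\bar2$ if $(-u,q)$ has type $1$ or $2$. Let $a\mapsto\bar a$ be a reflection of $\R^4$. The map $(a,b)\mapsto(\bar b,-\bar a)$ fixes $\alpha$ and $Q$ and reverses $P$, so it realises $u\mapsto-u$. The map $(a,b)\mapsto(\bar a,-\bar b)$ fixes $P$ and $Q$ and reverses $\alpha$, so it realises $t\mapsto-t$. The second symmetry preserves type $1$, and the product of the two preserves type $2$. In each case the symmetry acts linearly on the fibres of the collapsed sphere bundle, so each of the four types has a well-defined smooth structure.

A neighbourhood of the origin in flat $\R^7$, given by \eqref{flat} with $R=1$, is a smooth transition from type $2$ to type $1$ as $t$ increases. Applying the symmetries, we obtain all the transitions in the chain
\begin{equation}\label{chain}
1\ \to\ \bar2\ \to\ \bar1\ \to\ 2\ \to\ 1 .
\end{equation}
They may be translated in $t$ and $u$, and consecutive ones may be joined by interpolating $u_0,u_1,q_1$. Along the chain, $u(t,0)$ is constant, increasing, constant, decreasing and constant. The increase and the decrease can be any positive numbers.

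\emph{Step 3: a model independent of $R$.} Fix a small absolute constant $\epsilon>0$, and let $\Delta=[\frac1{400},\frac1{25}]$. For a large constant $w_1$, put
\[
H(w)=\epsilon\Big(\frac2\pi\arctan\frac w{w_1}\Big)^3,\qquad v_*=H(w)-mf(\sqrt t),\qquad q_*=\frac w{2t}.
\]
Then $H(w_1)=\epsilon/8$ and $wH'=O(\epsilon)$. For an absolute constant $c_0>0$,
\begin{equation}\label{H}
w^2H'\ge c_0w_1H^2\ \text{ for all }w,\qquad w^2H'\ge c_0\epsilon w_1\ \text{ for }w\ge w_1 .
\end{equation}
So for large $w_1$ the data $(v_*,q_*)$ satisfy \eqref{ineq} when $w\ge w_1$. They also satisfy it for $t$ near $\partial\Delta$, where $f(\sqrt t)$ is locally constant.

Near $\Delta\times\{0\}$ take the chain \eqref{chain}, with its four transitions in $(\frac1{64},\frac1{25})$. Let $v(t,0)$ go from $-m$ up to $\epsilon/16$ and then down to $0$, and let the data equal $(v_*,q_*)$ for $t$ near $\partial\Delta$. Note that
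\[
0<v_*(t,w_1)-v(t,0)<m+1 .
\]
For $w_1$ large we can therefore extend $v$ and $q$ to $\Delta\times[0,\infty)$ with $0<v_w<1$ and $q_w>0$, so that they equal $v_*$ and $q_*$ for $w\ge w_1$ and for $t$ near $\partial\Delta$.

The last inequality in \eqref{ineq} can now fail only on a compact subset of $\operatorname{int}\Delta\times(0,w_1)$, and increasing $q$ only improves it. Add to $q$ a term $\Lambda k_1(t)k_2(w)$, where $k_1,k_2\ge0$ have compact support in $\operatorname{int}\Delta$ and $(0,\infty)$, and $k_1k_2=1$ on that subset. Take $\Lambda$ large. Take $k_2$ non-decreasing up to $w_1$, and afterwards decreasing so slowly that $q_w$ stays positive. Then \eqref{ineq} holds for all $w>0$. The data equal $(v_*,q_*)$ near the three sides of some rectangle $\Pi=\Delta\times[0,w_2]$ other than $w=0$.

\emph{Step 4: gluing.} Let $k(t)$ be a cut-off function, equal to $1$ on $\Delta$ and supported in $(\frac1{500},\frac1{16})$. Let $\chi(r)$ equal $1$ for $r\le\frac1{16}$ and $0$ for $r\ge\frac18$. On the part of $E_1$ not lying over $\Pi$, use the coordinates \eqref{flat} and the data
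\[
v=\tfrac13r^3+k^2\chi H-mf(\sqrt t),\qquad q=\tfrac12R^2r,
\]
where $f(\sqrt t)$ means $1$ for $t\le0$. For $t\notin\operatorname{supp}k$ these give the form $\varphi_1$. As $R\to\infty$ they converge smoothly to $(v_*,q_*)$ on $\Pi$, and so do their coefficients $u_1,q_1$. For large $R$ we can thus patch them to the data of Step 3 by a cut-off near the three sides of $\Pi$. This defines $W$ and a closed $3$-form on it, which is a $\G$-structure over $\Pi$.

Consider the points outside $\Pi$ with $t\in\operatorname{supp}k$ and $r\le\frac1{16}$. At $w=0$ the data have type $1$. For $w>0$ we have $q\ge w$, $v_w\le\frac12$, $r_w\ge r/(2w)$ and $r_t=O(r)$. Hence
\[
4q^2v_w(1-v_w)\ge wr^3+2k^2w^2H',\qquad
v_t^2=O\big(r^6+k^2H^2+|f'(\sqrt t)|^2\big).
\]
Here $w\ge R^2r/500$, and wherever $f'(\sqrt t)\neq0$ we have $k=1$ and $w\ge w_1$. So \eqref{H} gives \eqref{ineq} if $w_1$, and then $R$, are large.

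For $t\in\operatorname{supp}k$ and $r\ge\frac1{16}$, both $\alpha$ and $d\alpha$ are $O(1/R)$ in the Euclidean norm. Our form is
\[
\varphi_1+d\big(k^2\chi H-mf(\sqrt t)\big)\wedge(\area+d\alpha)=\varphi_1+O(\epsilon)+O(1/R),
\]
which is positive. Finally, for $r\ge\frac18$ it differs from $\Theta$ by the differential of
\[
m\big(f_R-f(\sqrt t)\big)\area+m\,d\big(f(\sqrt t)\big)\wedge\alpha .
\]
This $2$-form and its differential are $O(R^{-2})$, and it vanishes for $\xi\ge R/3$. Cutting it off between $r=\frac14$ and $r=\frac12$, we obtain a closed $\G$-structure which equals $\Theta$ near $\partial E_1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Write $[\rho]=\sum_{i=1}^kr_ia_i$ as in the introduction. Suppose that $\rho$ extends to a closed form on a compact oriented $N$ with $\partial N=Y$. The image of $H^3(N;\R)$ in $H^3(Y;\R)$ is defined over $\Q$, so it contains each $a_i$. By Stokes' theorem $\langle a_i\cup a_j,[Y]\rangle=0$, and so $\mathcal D(\rho)=0$.

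Conversely, suppose that $\mathcal D(\rho)=0$. The form $\rho$ gives $Y$ a spin structure, and the classes $a_i$ give a map $Y\to K(\Q^k,3)$. The reduced integral homology of this space is $\Lambda^j\Q^k$ in degree $3j$, and zero in the other degrees. Since $\Omega_6^{\rm spin}=\Omega_3^{\rm spin}=0$ \cite{Mi}, the Atiyah--Hirzebruch spectral sequence gives
\[
\Omega_6^{\rm spin}\big(K(\Q^k,3)\big)\cong\Lambda^2\Q^k .
\]
The isomorphism is given by the numbers $\langle a_i\cup a_j,[Y]\rangle$. Hence $Y$ is the spin boundary of a compact manifold $N$ on which $\rho$ extends to a closed form $\varphi$.

Let $\omega$ tame $J_\rho$ and let $s$ be an outward collar coordinate vanishing on $Y$. After adding an exact form we may assume that $\varphi=\rho+d(s\omega)$ near $Y$. This is positive by (L1). A positive form corresponds to a metric and a unit spinor, and the spinor bundle has rank $8>7$. So there is a positive form $\psi$ on $N$ which equals $\varphi$ near $Y$.

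Apply (HA) to a field of $1$-jets of $2$-forms whose formal differential is $\psi-\varphi$. After adding an exact form to $\varphi$ and perturbing $\psi$, we may assume that $\varphi=\psi$ near the $6$-skeleton. Each open $7$-simplex is now an instance of case (I).

Fix $R$ large. In each simplex apply Proposition \ref{onedirection}, and add the form given by Lemma \ref{boxes}. For small $\varepsilon$, the result is positive outside the sets $E_{1/32}$ of the boxes. In the chart of each box it is $\varepsilon^3$ times an admissible form. By Lemma \ref{normalise} we can make it equal to $\varepsilon^3\Theta$ on $E_1$, keeping it positive outside $E_{1/32}$. Replacing each copy of $E_1$ by the manifold $W$ of Proposition \ref{filling}, with its form multiplied by $\varepsilon^3$, completes the proof.
\end{proof}

\begin{remark}
We did not assume $Y$ connected. Thus two closed $\SL$-structures are joined by some cobordism with a closed $\G$-structure if and only if they have the same invariant $\mathcal D$. In particular the relation of \cite[Section 4]{D}, with no restriction on the cobordism, is symmetric.
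\end{remark}

\section{Proof of Theorem B}\label{secB}

We use the Lie algebras $\mathfrak g_i$ and the coframes $(e^j)$ of \cite[Table 1]{FS}. Their structure constants are rational, and we take a lattice corresponding to this rational structure. Closed invariant forms with rational coefficients then have rational periods.

\begin{proof}[Proof of Theorem B]
If $[\rho]$ is a real multiple of a rational class, then $\mathcal D(\rho)=0$ and $\rho$ bounds. The mean convex forms in \cite[Table 2]{FS} have rational coefficients, except on $\mathfrak g_{16}$ and $\mathfrak g_{18}$. On $\mathfrak g_{18}$ there is an exact mean convex form \cite[Section 5]{FS}. On $\mathfrak g_{16}$, apply the automorphism which multiplies $e^1,e^3,e^4,e^5$ by $2^{1/4}$ and $e^6$ by $\sqrt2$. It takes the tabulated form to $\sqrt2\,(2e^{124}-e^{156}-e^{235}+e^{346})$. This proves the first statement.

On $\mathfrak g_{33}=(0,0,0,0,0,e^{12})$ the form $-e^{125}+e^{146}-e^{236}+e^{345}$ is closed and mean convex \cite[Table 2]{FS}. Apply the orientation-preserving automorphism
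\[
e^1\mapsto\sqrt2\,e^1,\qquad e^2\mapsto e^2/\sqrt2,\qquad e^6\mapsto e^6+\sqrt2\,e^5 .
\]
We obtain the mean convex form $\rho=a_1+\sqrt2\,a_2$, where
\[
a_1=-e^{125}+2e^{145}-e^{235}+e^{345},\qquad a_2=e^{146}-\tfrac12e^{236}.
\]
Both forms are closed and rational, and $a_1\wedge a_2=-2e^{123456}$. Hence $\mathcal D(\rho)\ne0$.
\end{proof}

\section{Proof of Theorem C}\label{secC}

We are now in case (II), and the manifold may not be changed. We shall thread a single tube through all the defects. Its model is the $t$-invariant form
\[
\Omega=R\,\omega_0+\eta+f_R\nu_0,\qquad \eta=\tfrac13|y|^3\area-\sum y_i\,dx_j\wedge dx_k .
\]
We have $d\eta=\rho_1$. On $\mathcal T$ we have $\Omega/R=\omega_0+O(1/R)$ and $d\Omega=\rho_{1-f_Rg}+O(1/R)$. Throughout this section $R$ is large, so $\Omega$ is a Liouville form on $\mathcal T\setminus E_{1/32}$. Put $b_0=\sum y_i\,dx_i$, so that $db_0=\omega_0$.

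We first use the pseudoconvexity of the tube to cut off a closed taming form.

\begin{lemma}\label{cutoff}
Let $c\in\{\frac18,\frac12\}$, and let $J$ be an almost complex structure on $\{c\le p\le2c\}$ with $J-J_0=O(1/R)$ in $C^1$. There is a $1$-form $b_J$, depending pointwise and smoothly on $J$, which vanishes for $p\le c$ and equals $b_0$ for $p\ge\frac32c$, and which has the following property. If $\ell>0$ and $d\log\ell=O(1/R)$, then $d(\ell b_J)$ tames $J$ on $\{c<p\le2c\}$.
\end{lemma}

\begin{proof}
The form $a_J=-\frac12dp\circ J$ equals $b_0+O(1/R)$ in $C^1$, and $dp\wedge a_J$ is non-negative on complex lines. Let $\chi_1(p)$ be non-decreasing, zero exactly for $p\le c$, and $1$ for $p\ge\frac54c$. Let $\chi_2(p)$ be $1$ for $p\le\frac54c$ and $0$ for $p\ge\frac32c$. Put $b_J=\chi_1\big(\chi_2a_J+(1-\chi_2)b_0\big)$. Then
\[
\ell^{-1}d(\ell b_J)=\chi_1'\,dp\wedge a_J+\chi_1\big(\omega_0+O(1/R)\big).\qedhere
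\]
\end{proof}

The next lemma repairs the core of a tube of any length. It depends on a parameter which has to increase along the tube, but which may increase arbitrarily slowly.

\begin{lemma}\label{core}
There is $\tau_0>0$ with the following property. For every interval $I$ and every function $\tau\colon I\to(-\tau_0,\tau_0)$ with $\tau'>0$, there is a Liouville form $\Omega_\tau$ on $\{t\in I,\ p\le1\}$ which equals $\Omega$ for $p\ge\frac14$. It depends locally on $\tau$, compatibly with translations in $t$.
\end{lemma}

\begin{proof}
Put $x_0=R\theta$, so that $d(e^\theta\Omega)=e^\theta\big(\varphi_{1-f_Rg}+O(1/R)\big)$. On a slice $t=\mathrm{const}$ of $\R^7$, use $(-x_0,-x_3,x_2)$ as the three $x$-coordinates. The function $p$ has the same expression in these coordinates, and $\varphi_1=\rho_1+dt\wedge\omega_0$. Since $\iota_{\partial_t}\Omega=-R\,dy_1+y_2\,dx_3-y_3\,dx_2$, we find
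\[
d(e^\theta\Omega)=d(e^\theta\sigma)+dt\wedge d(e^\theta b_0).
\]
Here $\sigma$ is the restriction of $\Omega$ to $t=\mathrm{const}$, and $b_0=-y_1\,dx_0-y_2\,dx_3+y_3\,dx_2$ is taken in the new coordinates.

The form $d\theta\wedge\sigma+d\sigma+f_Rg\,e$ is definite. As in the proof of Proposition \ref{onedirection}, Lemma \ref{pair} and (CI) give a $2$-form $\tilde\sigma$ on the $5$-dimensional cross-section, equal to $\sigma$ for $p\ge\frac1{16}$, such that $d(e^\theta\tilde\sigma)$ is definite. Choose a $\theta$-invariant form $\kappa_0$ on the slice which tames the corresponding almost complex structure. Put $\kappa=e^\theta\chi(p)\kappa_0$, where $\chi\ge0$ is positive for $p\le\frac18$ and vanishes for $p\ge\frac3{16}$.

For small $\tau_0$ and $|\tau|<\tau_0$, the form $\rho^\tau=d(e^\theta\tilde\sigma)+\tau\,d\kappa$ is definite. Its almost complex structure $J_\tau$ is $\theta$-invariant, is tamed by $\kappa_0$, and satisfies the hypothesis of Lemma \ref{cutoff} with $c=\frac18$. Now let $\tau=\tau(t)$ and put
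\[
\Phi=\rho^{\tau}+dt\wedge\big(d(e^\theta b_{J_{\tau}})+\tau'\kappa\big).
\]
This form is closed and $\mathcal L_{\partial_\theta}\Phi=\Phi$. Both terms in the bracket are non-negative on complex lines. The first is positive for $p>\frac18$ and the second for $p\le\frac18$. So $\Phi$ is positive by (L1), and we take $\Omega_\tau=e^{-\theta}\iota_{\partial_\theta}\Phi$.
\end{proof}

We call a $2$-form $\omega$ on $\mathcal T$ \emph{admissible} if $d\omega$ is admissible with some weight $s(t)$, and there is a function $\ell(t)>0$ such that
\begin{equation}\label{admissible2}
|\omega/\ell-\omega_0|\le\delta,\qquad s/\ell\le\delta,\qquad |(\log\ell)'|\le\delta,\qquad|(\log s)''|\le\delta .
\end{equation}

\begin{lemma}\label{insert}
Let $\omega$ be admissible on $\mathcal T$, and let $\tau$ be as in Lemma \ref{core}. There is a Liouville form on $\mathcal T$ which equals $\omega$ near $\{|x'|=3R\}\cup\{|y|=3\}$. The construction is local in $t$ and commutes with translations in $t$.
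\end{lemma}

\begin{proof}
The form $\Omega$ pulls back to zero on $y=0$, so $\Theta=d(s\Omega)$ is admissible with $\tilde\lambda=c=1$. Lemma \ref{normalise} gives $\omega'=\omega+\nu$ with $d\omega'=d(s\Omega)$ on $E_1$. Since $\omega'/\ell=\omega_0+O(\delta)$, it is a Liouville form outside $E_{1/32}$.

On $E_1$ the form $\omega'-s\Omega-d(\ell b_0)$ is closed and of size $O(R\delta\ell)$. By contracting the cross-sections we write it as $d\beta$, with $\beta=O(R^2\delta\ell)=O(\ell/R)$. The almost complex structure $J$ of $d(s\Omega)$ satisfies the hypothesis of Lemma \ref{cutoff} with $c=\frac12$. Let $\chi(p)$ be $0$ for $p\le\frac34$ and $1$ near $p=1$. On $E_1$, replace $\omega'$ by
\[
\omega''=s\Omega+d(\ell b_J+\chi\beta).
\]
This agrees with $\omega'$ near $p=1$, and it has the same differential. Its second term vanishes for $p\le\frac12$, tames $J$ for $\frac12<p\le\frac34$, and equals $\ell(\omega_0+O(1/R))$ for $p\ge\frac34$. So $\omega''$ is a Liouville form outside $E_{1/32}$, and it equals $s\Omega$ on $E_{1/2}$. On $E_{1/2}$, replace it by $s\Omega_\tau$. This is a Liouville form by conformal invariance.
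\end{proof}

The weight $s$ allows the tube to taper. Let $(T,x',y)$ be tubular coordinates along an arc, and let $r(T)>0$. The \emph{tube of radius $r$} is the map
\begin{equation}\label{taper}
(t,x',y)\longmapsto\big(T(t),\,rx',\,ry\big),\qquad dT/dt=r,
\end{equation}
defined on $\mathcal T$. It preserves the plane $y=0$, and its derivative is $r\big(\mathrm{Id}+O(R|r_T|)\big)$. Moreover $(\log r)_t=r_T$ and $(\log r)_{tt}=rr_{TT}$. If $\omega$ is close to $K\omega_0$ and $d\omega$ is close to $\rho_{\tilde\lambda}$, we use the weights $s=r^3$ and $\ell=Kr^2$. The errors caused by tapering depend only on $r_T$ and $rr_{TT}$. In particular, they do not depend on how small $r$ becomes.

\begin{proof}[Proof of Theorem C]
A definite $3$-form gives a spin structure. Conversely, on a spin $6$-manifold a unit real spinor gives an $\mathrm{SU}(3)$-structure, and hence a taming pair. We may assume that $Y$ is connected, and we start from such a pair. Fix $R$ large, and then $L$ large in terms of $R$.

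\emph{Step 1: the two ends of the tube.} Along the $x_1$-axis, the form $\omega_b=\omega_0+\eta$ has $(\omega_b,d\omega_b)=(\omega_0,\rho_1)$. So it is a Liouville form near a thin cylinder $A=[-1,1]\times B^5$. Let $r_1$ be small. Then $\omega_b$ is admissible, with $\tilde\lambda=1$ and $c=0$, on the tube of constant radius $r_1$ about the axis. The same holds for the radius $r_2+(r_1-r_2)\chi(T)$, for every $r_2\in(0,r_1)$. Here $\chi$ is a fixed cut-off function, equal to $0$ for $|T|\le\frac12$ and to $1$ for $|T|\ge\frac34$.

Apply Lemma \ref{insert} on the tube of constant radius, extended slightly beyond $A$, with some function $\tau_A$. We obtain a Liouville form $\omega_A$ near $A$. Embed $A$ in $Y$, preserving orientation. As $A$ is contractible, we can deform the given taming pair so that it equals $(\omega_A,d\omega_A)$ near $A$.

\emph{Step 2: the defects.} Triangulate $Y$ with $A$ as a subcomplex. By (HA) we may assume that the pair has the form $(\omega,d\omega)$ near $A$ and near the $5$-skeleton. Each remaining open simplex is an instance of case (II). Apply Proposition \ref{onedirection}, and add the form given by Lemma \ref{boxes}. For small $\varepsilon$, the resulting form $\omega$ is Liouville outside the sets $\{|t|\le L/8,\ p\le\frac1{32}\}$ of the boxes.

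In each box, let $h$ be the affine function with $e^h=\varepsilon^{-3}$ and $dh=-a$ at the centre. As $\varepsilon\to0$, we have in the chart of the box
\[
e^h\omega=\frac K\varepsilon\big(\omega_0+o(1)\big),\qquad
d(e^h\omega)=\rho_{\tilde\lambda-Fg}+O(1/R),
\]
with $K$ evaluated at the centre. The pull-back of $d(e^h\omega)$ to $y=0$ is $o(1)$.

Write $T$ for the first coordinate of the box. Let $\chi'$ be a fixed cut-off function, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. For $|T|\le3L$ consider the tube of radius $r_2+(1-r_2)\chi'(T/L)$. It contains all the points of the box where $\omega$ is not Liouville. Since $L$ is large, we can fix $\varepsilon$ so small that $e^h\omega$ is admissible on all these tubes, with strict inequalities, for every $r_2\in(0,1)$. Here $c=f(|T|/L)$.

\emph{Step 3: joining the tubes.} Let $\omega^\flat$ be $\omega_b$ on $A$ and $\omega$ outside $A$. It is smooth except at the two discs where the tube of Step 1 meets $\partial A$. Choose an embedded arc $\Gamma$ which begins with the segment $[-1,-\frac14]$ of the axis of $A$, runs through the segment $[-3L,3L]$ of the axis of every box, and ends with the segment $[\frac14,1]$ of the axis of $A$. We choose the connecting arcs to avoid the closed parts of the above tubes where the radius may exceed $r_2$. These parts lie in disjoint balls independent of $r_2$, so $\Gamma$ can be chosen independently of $r_2$.

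At a point of a connecting arc, $\omega^\flat$ is a Liouville form. Choose there an oriented frame whose first vector points along $\Gamma$, and the $1$-jet of a function $h$. These choices express $(e^h\omega^\flat,d(e^h\omega^\flat))$ as a taming pair on $\R^6$. Every taming pair is obtained in this way, and the choices giving a fixed pair form a copy of $\mathrm{SU}(2)$. To see this, take the pair $(\omega_0,\rho_1)$. The covector $dh$ is determined by making $d(e^h\omega^\flat)$ primitive, and the value of $h$ by normalising its length. What remains is the choice of an $\mathrm{SU}(3)$-frame with prescribed first vector.

Since $\mathrm{SU}(2)$ is connected, we can extend the tubular coordinates and the function $h$ along the connecting arcs so that this pair follows any prescribed path with the given ends. On the two segments in $A$ we take $h=0$. Near a box, we let the error terms go to zero and the coefficients of $\omega_0$ and $e$ go to $1$. Away from the boxes, we keep the pair equal to $(\omega_0,\rho_1)$. The pointwise inequalities for $\omega/\ell$ and $d\omega/s$ in \eqref{admissible} and \eqref{admissible2} then hold strictly along the connecting arcs.

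Give the tube the radius $r_2$ along these arcs. For $r_2$ small enough, the whole tube about $\Gamma$ is embedded and $e^h\omega^\flat$ is admissible on it. Indeed, on the connecting arcs the ratio $s/\ell$, the variation across the tube and the rescaled derivatives all tend to zero with $r_2$.

The tube is now very long. However, we can still choose a function $\tau$ along it, with $\tau'>0$, which agrees with $\tau_A$ near the two ends. Apply Lemma \ref{insert} and multiply by $e^{-h}$. Because the construction is local in $t$, the result agrees with $\omega_A$ near the two ends of the tube. Together with $\omega^\flat$ outside the tube, it defines a smooth Liouville form on $Y$.

\emph{Step 4: the homotopy class.} The space of taming pairs on $\R^6$ is homotopy equivalent to $\mathrm{SO}(6)/\mathrm{SU}(3)=\R\mathrm P^7$. Hence two taming pairs on $Y$ are homotopic if they induce the same spin structure. Choose loops generating $\pi_1(Y)$ which avoid $A$ and the compact subsets of open simplices where $\omega$ was modified, and choose $\Gamma$ and its tube disjoint from them. Near these loops the pair was not changed after the application of (HA). So the spin structure is the original one.
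\end{proof}

\begin{corollary}\label{complete}
For every closed spin $6$-manifold $Y$ there is a complete $7$-manifold with a closed $\G$-structure which, outside a compact set, is self-similar with link $Y$.
\end{corollary}

\begin{proof}
Let $\omega$ be a Liouville form on $Y$. Since $d\omega$ is exact, $\mathcal D(d\omega)=0$. The proof of Theorem A gives a compact filling whose form equals $d(e^\theta\omega)$ on a collar of the boundary $\theta=0$. Attach $[0,\infty)\times Y$. The metric on this end is $e^{2\theta/3}$ times a $\theta$-invariant metric, so it is complete.
\end{proof}

\end{document}
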